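\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{Rk}{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}

\title{Existence and selection of narrow Saffman--Taylor fingers and needle crystals for anisotropies of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study travelling waves of the one-phase Hele-Shaw problem with anisotropic surface tension. This problem describes viscous fingers in a channel, and needle crystals in the quasi-stationary limit. For every anisotropy $1-\alpha\cos N\theta$ with $0<\alpha<1$, we prove that fingers of any prescribed relative width $\lambda<1/2$, and needle crystals, exist for infinitely many values of the surface tension. We then give a selection rule for all anisotropies that are even trigonometric polynomials, and compute it explicitly in the fourfold case.
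\end{abstract}

\section{Introduction}

When air is pushed into a viscous fluid held between two plates, the interface takes the shape of a finger that moves at constant speed. The tip of a crystal growing in an undercooled melt behaves in a similar way. If surface tension is neglected, both problems have a continuum of travelling waves: Saffman and Taylor \cite{ST} found a finger of every relative width $\lambda\in(0,1)$, and Ivantsov \cite{Iv} a parabolic needle crystal of every speed. Experiments show a single shape. In an ordinary cell the finger fills at least about half of the channel, but much narrower fingers appear when a preferred direction is engraved on the plates \cite{RCG}.

The accepted explanation is known as \emph{microscopic solvability}; see \cite{KKL,BM} for reviews. A small surface tension destroys the continuum through terms that are smaller than all its powers. If it is isotropic, only fingers with $\lambda>1/2$ survive \cite{CDHPP,HL,Sh}, and there is no needle crystal. If it is anisotropic, narrow fingers \cite{DM} and needle crystals \cite{BP,BHL,Ta} should exist for a discrete set of its values. These predictions rest on formal matched asymptotics and on numerical computations. Our purpose is to prove the last of them, with no smallness condition on the anisotropy.

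\medskip

We identify the plane with $\mathbb C$. For $\lambda\in(0,1/2)$ the container is the channel $\{|\Im z|<R\}$, with $R=\pi(1-\lambda)/(2\lambda^2)$, and for $\lambda=0$ it is the whole plane. The unknowns are a smooth simple curve $\Gamma$, symmetric about the real axis and moving to the right at unit speed, and a function $u$ (pressure or temperature) in the part $\Omega$ of the container ahead of $\Gamma$. The equations are
\begin{equation}\label{pb}
\left\{\begin{array}{ll}
\Delta u=0&\text{in }\Omega,\\
u=-\sigma\, d(\theta)\kappa,\quad \partial_\nu u=-\cos\theta&\text{on }\Gamma,\\
\partial_\nu u=0&\text{on the walls, if }\lambda>0.
\end{array}\right.
\end{equation}
On $\Gamma$, $\nu=e^{i\theta}$ is the normal pointing into $\Omega$, and $\kappa$ is the curvature, positive for a convex finger. The number $\sigma>0$ is the dimensionless surface tension and $d$ is the surface stiffness. If $\lambda>0$, we require that $\Gamma$ have the asymptotes $\Im z=\pm\lambda R$ as $\Re z\to-\infty$, and that $\nabla u\to(-\lambda,0)$ far ahead. If $\lambda=0$, we require that $\Gamma$ be asymptotic to the parabola $\Re z=-(\Im z)^2/2$, and that $u=-\Re\sqrt{2z}+O(1)$ at infinity. This last case is the one-sided model of a needle crystal at zero P\'eclet number. We use the word \emph{finger} in both cases.

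\medskip

Few of the predictions above have been proved. For isotropic surface tension, Tanveer and Xie \cite{TX} excluded fingers with $\lambda<1/2$ when $\sigma$ is small. In \cite{XT} they reduced the existence of fingers with $\lambda$ near $1/2$ to the vanishing of a Stokes constant. The work closest to ours is that of Xie \cite{Xie}. He showed that for \emph{weak} fourfold anisotropy the existence of a needle crystal is again equivalent to the vanishing of a Stokes constant, whose zeros were known from numerical computations. Polygonal fingers for crystalline energies were studied by Almgren \cite{Al}, by a combination of analysis and numerics. We know of no earlier existence proof for narrow fingers, nor for needle crystals at a fixed anisotropy of arbitrary size.

Several ideas below come from this literature. Relaxing the problem at the tip goes back to Vanden-Broeck \cite{VB}. Continuation to a complex singularity, where an inner equation takes over, is the method of Kruskal and Segur \cite{KS}. It was applied to fingers in \cite{CDHPP} and made rigorous in \cite{TX,XT,Xie}. Positivity of series coefficients was used for a model equation in \cite{HM}. Estimating the difference of two exact solutions through a linear equation is standard in the study of splitting of separatrices \cite{Ge}.

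\medskip

We work under the following assumption.
\begin{ass}\label{ass}
$\lambda\in[0,1/2)$, and $d(\theta)=\sum_{l=0}^Nd_l\cos l\theta$ has real coefficients, satisfies $d_N\ne0$, and is positive on $\mathbb R$.
\end{ass}

Throughout, $\eps=\lambda/(1-\lambda)\in[0,1)$, $\HH=\{\Re y>0\}$, and $\HH_\lambda=\HH\setminus[1/\eps,\infty)$, with $\HH_0=\HH$. We set
\[
j(y)=1-\eps^2y^2,\qquad p_0(y)=1+y,\qquad z_0(y)=\int_0^y\frac{p_0}{j},\qquad \mathcal W(y)=\int_0^y\frac{s\,ds}{j(s)}.
\]
For $\sigma=0$, the solution of Saffman--Taylor or Ivantsov is $\Omega=z_0(\HH_\lambda)$, $u\circ z_0=\Re(\mathcal W-z_0)$. The imaginary axis is mapped to $\Gamma$, and the two sides of the slit to the walls. A finger is called \emph{$\Lambda$-regular} if $\Omega=z(\HH_\lambda)$ and $u\circ z=\Re(\mathcal W-z)+\mathrm{const}$, where $z$ is a conformal map that commutes with conjugation and is smooth up to the imaginary axis, and if
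\[
n:=z'/z_0'\ \text{ is holomorphic in }\HH,\qquad \sup_{\HH}|n-1|\le\Lambda\sigma .
\]

Section~\ref{s:main} contains three results: existence of fingers (Theorem~\ref{th1}), the general selection rule (Theorem~\ref{th2}), and its explicit form for fourfold anisotropy (Theorem~\ref{th3}). They are proved in Sections~\ref{s:1}, \ref{s:2} and~\ref{s:3}. Linear estimates are gathered in the Appendix.

\section{Main results}\label{s:main}

Our first result is the existence of narrow fingers and of needle crystals.

\begin{thm}\label{th1}
Let $d,\lambda$ satisfy Assumption~\ref{ass}, and suppose that $d(it)=0$ for some $t\in\mathbb R$. There exist $\Lambda,k_*,l_*>0$ such that every interval of length $l_*$ in $[k_*,\infty)$ contains a number $k$ for which \eqref{pb}, with $\sigma=k^{-2}$, has a $\Lambda$-regular finger.
\end{thm}

The hypothesis holds whenever $d_N<0$. It therefore covers $d(\theta)=1-\alpha\cos N\theta$ for all $N\ge1$ and all $\alpha\in(0,1)$, which includes the cubic and hexagonal symmetries. There are two main obstacles in the proof.
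\begin{itemize}
\item The problem is nonlocal, has no comparison principle, and has one solvability condition whose defect is exponentially small in $k$. We have to find the sign of this defect.
\item The defect is generated at complex singularities where the equation is fully nonlinear. Their number and position depend on $d$.
\end{itemize}
We keep $d$ fixed and let $\sigma\to0$. All the relevant singularities then lie on one vertical segment and have the same inner equation, which depends only on $N$. Existence no longer requires a Stokes constant to vanish. It requires that one \emph{does not} vanish, and this we can prove.

\medskip

The second result treats every $d$. In Section~\ref{ss:geo} we associate with $d$ and $\lambda$, through a scalar differential equation, a finite nonempty set $\mathcal B=-\mathcal B\subset\mathbb R$ and phases $\varphi_B$ with $\varphi_{-B}=-\varphi_B$ modulo $2\pi$. Let
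\begin{equation}\label{Theta}
\Theta(k)=\sum_{B\in\mathcal B}\cos(kB+\varphi_B).
\end{equation}

\begin{thm}\label{th2}
Let $d,\lambda$ satisfy Assumption~\ref{ass}.
\begin{description}
\item[(a)] If $\Lambda$ is fixed and $\Lambda$-regular fingers exist for a sequence $\sigma_l\to0$, then $\Theta(\sigma_l^{-1/2})\to0$.
\item[(b)] There exists $\Lambda$ with the following property. For every $\delta>0$, and all $k,k'$ large enough with $\Theta(k)\ge\delta$ and $\Theta(k')\le-\delta$, there is a $\Lambda$-regular finger with $\sigma^{-1/2}$ between $k$ and $k'$.
\item[(c)] If $\mathcal B\ne\{0\}$, the conclusion of Theorem~\ref{th1} holds. If $\mathcal B=\{0\}$, then for every $\Lambda$ there is no $\Lambda$-regular finger when $\sigma$ is small.
\end{description}
\end{thm}

Finally, we consider the anisotropy that is most often used in the physical literature.

\begin{thm}\label{th3}
Let $\lambda\in[0,1/2)$ and $d(\theta)=1-\alpha\cos4\theta$, with $0<\alpha<1$. Define $t_0>0$ by $\alpha\cosh4t_0=1$, and
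\[
B=\int_{t_0}^\infty\frac{e^{-t/2}\,dt}{\cosh^3t\,(1-\eps^2\tanh^2t)\sqrt{\alpha\cosh4t-1}} .
\]
There exists $\Lambda$ such that, for every large integer $l$, there is a $\Lambda$-regular finger with surface tension $\sigma_l$, where
\[
B\,\sigma_l^{-1/2}=\pi\Big(l+\frac1{22}\Big)+o(1)\qquad\text{as }l\to\infty.
\]
Conversely, along any sequence of $\Lambda'$-regular fingers with $\Lambda'$ fixed and $\sigma\to0$, the distance from $B\sigma^{-1/2}$ to $\pi(\mathbb Z+\frac1{22})$ tends to $0$.
\end{thm}

The law $\sigma_l\sim\mathrm{const}\cdot l^{-2}$ is the one expected from the formal theory \cite{BM,Ta}. For a needle crystal of given P\'eclet number, $\sigma$ is proportional to the physical speed, so that Theorem~\ref{th3} quantises the speed. Our results concern large $l$. They do not identify the fastest crystal, and we do not study uniqueness, stability, or positive P\'eclet numbers.

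\section{Proof of Theorem \ref{th1}}\label{s:1}

We first solve the problem up to a defect $\mu$ located at the tip. We then compute $\mu$ by continuation into the complex plane. The proof is completed in Section~\ref{ss:end}. From now on $k=\sigma^{-1/2}$ is large, and the constants $c,C>0$ do not depend on $k$.

\subsection{Existence of solutions to a relaxed problem}

On the axis $y=i\eta$ we write
\[
\jp\eta=(1+\eta^2)^{1/2},\qquad\vartheta=\arctan\eta,\qquad r=\frac{\jp\eta}{j(i\eta)},\qquad\partial=\frac1r\,\partial_\eta .
\]
Let $m=1$ if $\lambda=0$ and $m=-1$ if $\lambda>0$. Then $r\asymp\jp\eta^m$ and $|r_\eta|\le Cr^2$. If $z'=p/j$, with $p=np_0$, then on $\Gamma$
\[
\theta=\arg p=\vartheta+\arg n,\qquad\kappa=\partial\theta/|n| .
\]
The function $u=\Re(\mathcal W-z)$ is harmonic. It satisfies the Neumann conditions of \eqref{pb}, because $\Im\mathcal W$ is constant on the axis and on each side of the slit. Since $u_\eta=(\Im p-\eta)/j$, the remaining condition holds, up to a constant added to $u$, if and only if the following equation holds with $\mu=0$:
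\begin{equation}\label{relaxed}
\Im p-\eta+\sigma\jp\eta\,\partial\Big(\frac{d(\theta)\,\partial\theta}{|n|}\Big)=\mu h,\qquad h(\eta)=h_0(k\eta).
\end{equation}
Here $h_0$ is a fixed smooth, real, odd function supported in $[-1,1]$, such that
\[
h_1:=\int h_0(s)\sin(k_0s)\,ds\ne0,\qquad k_0:=d(0)^{-1/2}.
\]

Let $\|\cdot\|$ be the norm of $L^2(d\eta)$. We identify the Hardy space $\mathcal H^2$ of $\HH$ with its boundary values. Let $\mathcal X$ be the real space of functions with $G(-\eta)=\overline{G(\eta)}$ and
\[
\|G\|_k:=\|G\|+k^{-1}\|\partial G\|+k^{-2}\|\partial^2G\|<\infty .
\]
Let $\mathcal Y$ be the space of real odd functions with $\|f\|_{\mathcal Y}:=\|\jp\eta^mf\|<\infty$. Finally, let
\[
\mathcal L=1+\sigma a\,\partial_\eta^2,\qquad a=d(\vartheta)e^{-i\vartheta}r^{-2}.
\]
The interpolation and Sobolev inequalities on intervals of length $(kr)^{-1}$ give
\begin{equation}\label{sob}
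\|G\|_k\le C(\|G\|+\|\mathcal LG\|),\qquad|G|+k^{-1}|\partial G|\le C(kr)^{1/2}\|G\|_k .
\end{equation}

\begin{prop}\label{p:relaxed}
Let $d,\lambda$ satisfy Assumption~\ref{ass}. For all large $k$, equation \eqref{relaxed} has a solution $\mu=\mu(k)\in\mathbb R$, $n=1+p_0^{-1-m}G$, with $G\in\mathcal X\cap\mathcal H^2$ and, if $\lambda>0$, $G(1/\eps)=0$. The function $k\mapsto\mu(k)$ is continuous, $n$ is continuous on $\overline\HH$, and
\begin{equation}\label{bounds}
\|G\|+|\mu|\le C\sigma,\qquad|n-1|\le C\sigma|p_0|^{-1-m/2}\quad\text{in }\overline\HH .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{p:relaxed}]
Put $\phi=n-1=p_0^{-1-m}G$ and $f_0=\jp\eta\,\partial(d(\vartheta)\partial\vartheta)$. We write the left side of \eqref{relaxed}, which is real and odd, as
\[
\sigma f_0+\Im(p_0^{-m}\mathcal LG)+\mathcal E(G).
\]
This defines $\mathcal E$, and $\mathcal E(0)=0$. We have
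\[
\partial\Big(\frac{d(\theta)\partial\theta}{|n|}\Big)=\Im\Big(\frac{d(\theta)\,\partial^2\phi}{n|n|}\Big)+Q(\eta,\phi,\partial\phi),
\]
where $Q$ and its derivatives in the last two variables are bounded, uniformly in $\eta$, when $|\phi|\le1/2$ and $\partial\phi$ is bounded. The linearisation of the first term at $\phi=0$ accounts for the second derivative in $\mathcal L$. Hence, for a variation $\tilde G=p_0^{1+m}\tilde\phi$,
\begin{equation}\label{DE}
\jp\eta^m|D\mathcal E(G)\tilde G|\le C\sigma\big(|\tilde G|+|\partial\tilde G|+|\phi|\,|\partial^2\tilde G|+|\tilde\phi|\,|\partial^2G|\big).
\end{equation}
By \eqref{sob}, $|\phi|+k^{-1}|\partial\phi|\le Ck^{1/2}\jp\eta^{-1-m/2}\|G\|_k$. It follows that $\mathcal E:\mathcal X\to\mathcal Y$ has Lipschitz constant at most $C/k$ on the ball $\|G\|_k\le k^{-3/2}$.

Let $G_1=-\sigma\Pi(2ip_0^mf_0)$, where $\Pi$ is the modified projection on $\mathcal H^2$ defined in Appendix~\ref{a:lin}. By \eqref{Eid}, $\Im(p_0^{-m}G_1)=-\sigma f_0$. The $l$-th derivative of $p_0^mf_0$ is $O(\jp\eta^{-1-l})$, and the orthogonal projection on $\mathcal H^2$ commutes with $\partial_\eta$ and $\eta\partial_\eta$. Therefore $\|G_1\|_1\le C\sigma$, and \eqref{DE} gives $\|\mathcal E(G_1)\|_{\mathcal Y}\le C\sigma^2$.

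Let $\mathcal T$ and $\mu(\cdot)$ be given by Lemma~\ref{l:inverse}. The pair $G=G_1+\mathcal Tf$, $\mu=\mu(f)$ solves \eqref{relaxed} if
\[
f=-\big[\Im(p_0^{-m}\mathcal L\mathcal Tf)-f-\mu(f)h\big]-\sigma\Im(p_0^{-m}a\,\partial_\eta^2G_1)-\mathcal E(G_1+\mathcal Tf).
\]
The right side has norm $O(\sigma^2)$ at $f=0$, and Lipschitz constant $O(k^{-1/4})$ on a ball of $\mathcal Y$ of radius $C\sigma^2$. It has a fixed point in this ball, which depends continuously on $k$. We obtain $\|\mathcal Tf\|_k+|\mu|\le Ck^{-13/4}$.

We now apply \eqref{sob} to $\mathcal Tf$, and its version with $k=1$ to $G_1$. This proves \eqref{bounds} on the axis. The function $p_0^{-m/2}G$ belongs to the Smirnov class and has bounded continuous boundary values. It is thus their Poisson integral, which proves the remaining claims.
\end{proof}

\begin{lem}\label{l:finger}
If $k$ is large and $\mu(k)=0$, the solution of Proposition~\ref{p:relaxed} defines a $\Lambda$-regular finger, with $\Lambda$ independent of $k$.
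\end{lem}

\begin{proof}[Proof of Lemma \ref{l:finger}]
Let $g=p-p_0=p_0^{-m}G$. If $\lambda>0$, then $g/j$ is holomorphic in $\HH$ and is $O(\sigma|p_0|^{-3/2})$. If $\lambda=0$, it is $O(\sigma(\Re y)^{-1/2}|p_0|^{-1})$. In both cases
\[
z(y):=z_0(y)-\int_0^\infty(g/j)(y+s)\,ds
\]
satisfies $z'=nz_0'$ and $|z-z_0|\le C\sigma|p_0|^{-1/2}$, and $z-z_0$ is real on the real axis. The slit is therefore mapped to the walls, and the conditions at infinity hold.

The function $\mathcal W$ maps the first quadrant onto a convex set, either a half-plane or a strip. The argument of $dz/d\mathcal W=n\,(1+1/y)$ lies within $C\sigma$ of $[-\pi/2,0]$. Integrating along segments, we see that $z$ is injective on the closed quadrant (deprived of $1/\eps$). Moreover, by \eqref{bounds},
\[
\Im z(i\eta)=\int_0^\eta\frac{1+\Re g}{j}\,ds=(1+O(\sigma))\Im z_0(i\eta).
\]
The maximum principle then shows that $\Im z>0$ in the quadrant, and that $\Im z<R$ if $\lambda>0$. By symmetry $z$ is injective on $\HH_\lambda$ and on the axis. It is proper, so its image is the region ahead of $\Gamma=z(i\mathbb R)$.

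Finally, suppose that $\log n\in H^s_{loc}$ on the axis, as is the case for $s=2$. Then \eqref{relaxed} gives $\theta\in H^{s+1}_{loc}$. The conjugate function $\log|n|$ has the same local regularity as $\arg n$. By induction, $z$ is smooth up to the axis.
\end{proof}

\subsection{Continuation of the finger without surface tension}\label{ss:geo}

We define
\begin{equation}\label{chi}
\chi(\eta)=i\int_0^\eta\frac{r\,e^{-i\vartheta/2}}{\sqrt{d(\vartheta)}}\,ds .
\end{equation}
The curve $\mathcal C=\chi(\mathbb R)$ is convex and symmetric about the real axis. Its tangent is vertical only at $0$, and $\Re\chi\to\infty$ along both branches. Let $\mathcal O$ be the open convex region on its right, and $\mathcal O_x=\mathcal O\cap\{\Re\chi<x\}$. From now on $\chi$ is the independent variable, and primes denote $d/d\chi$.

On $\mathcal C$ we put $\omega=e^{-i\vartheta}$, so that $y=(1-\omega^2)/(1+\omega^2)$. This relation maps $\{|\omega|<1\}$ into $\HH$. We define
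\[
D(\omega)=\sum_{l=0}^Nd_l\frac{\omega^l+\omega^{-l}}2,\qquad
J(\omega)=\frac{(1+\omega^2)\big((1+\omega^2)^2-\eps^2(1-\omega^2)^2\big)}8,\qquad V=\frac{DJ^2}{\omega^5}.
\]
Thus $D(e^{i\theta})=d(\theta)$, and $J=\omega^3j\cos^3\vartheta$ on $\mathcal C$. It follows from \eqref{chi} that
\begin{equation}\label{omega}
\omega'^2=V(\omega),\qquad\omega''=\tfrac12\frac{dV}{d\omega}(\omega),\qquad\omega(0)=1,\qquad\omega'(0)=-\sqrt{d(0)}.
\end{equation}
The Laurent polynomial $V$ has a pole of order $N+5$ at $0$. Its multiple zeros are equilibria of \eqref{omega}, so $\omega$ never reaches them. In particular $J(\omega)\ne0$. We set
\[
\gamma=\frac2{N+7},\qquad\beta=\frac32-5\gamma=\frac{3N+1}{2(N+7)}>0 .
\]

\begin{lem}\label{l:geo}
There exists $A\in(0,\infty)$ such that $\omega$ is holomorphic in $\mathcal O_A$, with $0<|\omega|<1$ and $\omega'\ne0$. The open segment $I=\mathcal O\cap\{\Re\chi=A\}$ contains a finite nonempty set $A+i\mathcal B$ of \emph{singular points}, with $\mathcal B=-\mathcal B$. Near such a point $\chi_*$, $\omega$ is a holomorphic function of $(\chi_*-\chi)^\gamma$ with a simple zero. Across the other points of $I$, $\omega$ extends holomorphically, with $0<|\omega|<1$.
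\end{lem}

\begin{proof}[Proof of Lemma \ref{l:geo}]
Near each point of $\mathcal C$, $\omega$ is a biholomorphism that sends the right side of $\mathcal C$ into the unit disc. Let $A>0$ be the supremum of the $x$ such that $\omega$ is holomorphic in $\mathcal O_x$ with $0<|\omega|<1$. If $A=\infty$, then $\omega$ is bounded in $\mathcal O$ and has the different limits $\mp i$ along the two branches of $\mathcal C$. This contradicts Lindel\"of's theorem, so $A<\infty$.

\emph{Step 1: $\omega'\ne0$ in $\mathcal O_A$.} If $\omega'(\chi_0)=0$, then $\omega(\chi_0+t)=\omega(\chi_0-t)$ by \eqref{omega}. We apply this on the vertical chord of $\mathcal O$ through $\chi_0$. The nearer endpoint, where $|\omega|=1$, must be reflected to the other endpoint. But $\omega$ takes different values $e^{\pm i\vartheta}$ at these two points.

\emph{Step 2: behaviour on $I$.} By \eqref{omega}, $\omega^{1/\gamma}$ has a bounded derivative in the convex set $\mathcal O_A$. Hence $|\omega|$ has a limit at each point of $I$. Where this limit is not zero, $\omega'$ is bounded and \eqref{omega} extends $\omega$ holomorphically. At a point $\chi_*$ where it is zero,
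\[
\chi_*-\chi=\pm\int_0^\omega V^{-1/2}=\mathrm{const}\cdot\omega^{1/\gamma}(1+O(\omega)),
\]
and the last factor is holomorphic in $\omega$. This gives the stated expansion. The singular points are thus isolated. They do not accumulate at the ends of $I$, and they are symmetric because $\omega(\bar\chi)=\overline{\omega(\chi)}$.

\emph{Step 3: $|\omega|<1$ on $I$.} Suppose that $|\omega(\chi_0)|=1$ with $\chi_0\in I$. Since $|\omega|\le1$ on the left of $I$, the number $\omega'/\omega$ is real and nonnegative at $\chi_0$. On the unit circle, $V/\omega^2=D\,(J/\omega^3)^2/\omega$, where $D>0$ and $J/\omega^3$ is real. As $J(\omega)\neq0$, we get $\omega(\chi_0)=1$ and $\omega'(\chi_0)=-\omega'(0)$. Then $\omega(\chi_0-\chi)=\omega(\chi)$ on $[0,\chi_0]$, so $\omega'(\chi_0/2)=0$. This contradicts Step 1.

If there were no singular point, Steps 2 and 3 would allow us to increase $A$. Hence $\mathcal B\ne\emptyset$.
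\end{proof}

The zeros of $\omega'$ on $I$ will be called \emph{critical points}. They are simple and finite in number. We call \emph{special} the points that are singular or critical, and we denote by $\rho(\chi)$ the distance from $\chi$ to this set. Let
\[
q=-\frac{\omega\omega'}{J},\qquad\Phi(v)=\frac{2D(v)}{v^2},\qquad K_0=2q^2J,\qquad b=\Phi(\omega)\omega'=-qK_0,\qquad e=\frac1{q^{5/2}J},
\]
where $J=J(\omega)$ and $e(0)>0$. Notice that $q^2=D(\omega)/\omega^3$. Near a critical point, $|q|\asymp\rho$ and $|e|\asymp\rho^{-5/2}$. Near a singular point $\chi_*=A+iB$, the functions $q$, $K_0$, $b$ behave like the powers $2\gamma-1$, $4\gamma-2$, $6\gamma-3$ of $\chi_*-\chi$, and
\begin{equation}\label{eB}
e(\chi)\sim e_B\,(\chi_*-\chi)^{1+\beta},
\end{equation}
with the principal branch. The modulus $|e_B|$ is determined by the leading coefficient of $V$ at $0$. \emph{It is therefore the same for all $B\in\mathcal B$.} Also $e_{-B}=\overline{e_B}$. The phases in \eqref{Theta} are $\varphi_B=\arg e_B$.

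\medskip

Let $\chi_1,\dots,\chi_Q$ be the special points, ordered upwards, and fix $\varphi_0<\pi/2$ larger than all the $|\arg\chi_l|$. Take $\delta>0$ small. For $0<l<Q$, let $\xi_l=(\chi_l+\chi_{l+1})/2+\delta$, and let $U_l$ be the closed quadrilateral with vertices $0,\chi_l,\xi_l,\chi_{l+1}$. Let $\xi_0$ and $\xi_Q$ be the points of the lower and upper branches of $\mathcal C$ with real part $A+\delta$. Let $U_Q$ be bounded by $[0,\chi_Q]$, $[\chi_Q,\xi_Q]$ and the arc of $\mathcal C$ from $\xi_Q$ to $0$. We define $U_0$ in the same way, using $\chi_1$ and $\xi_0$.

For small $\delta$ these sets are convex. On each of them, away from its special vertices, $\omega$ is holomorphic, $0<|\omega|\le1$ and $\omega'\ne0$. The sets $U_{l-1}$ and $U_l$ share the edge $[0,\chi_l]$. The angle of $U_l$ at $\chi_l$ contains the upward vertical direction in its interior, and that of $U_{l-1}$ contains the downward one.

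\subsection{Continuation of the solutions of the relaxed problem}

We fix $\Lambda$, and call a solution $(n,\mu)$ of \eqref{relaxed} \emph{admissible} if $n$ is holomorphic in $\HH$, continuous on $\overline\HH$, locally $H^2$ on the axis, and
\[
\sup_{\HH}|n-1|+|\mu|\le\Lambda\sigma.
\]
Constants may now depend on $\Lambda$. Through $y=(1-\omega^2)/(1+\omega^2)$, we regard $n$ as a given function on each $U_l$. It is holomorphic inside, and $n=1+O(k^{-2})$. This is the only information we will use about the nonlocal part of the problem.

On $\mathcal C$, put $v=e^{-i\theta}$ and $K=2d(\theta)\kappa$. Then $\bar p=pv^2$, $|p|=pv$ and $\chi_\eta=ip_0/(jq)$. Where $h=0$, the definition of $K$ and \eqref{relaxed} become
\[
\Phi(v)v'=-qnK,\qquad\sigma K'=-q\big(n(v^2-1)-(\omega^2-1)\big).
\]
We introduce new unknowns by
\[
\int_\omega^v\Phi(s)\,ds=bX_1,\qquad K=K_0(1+kX_2).
\]
They satisfy
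\begin{equation}\label{sys}
\left\{\begin{aligned}
X_1'&=knX_2-\frac{b'}bX_1+n-1,\\
X_2'&=kn\Psi(\chi,X_1)-\frac{K_0'}{K_0}\Big(X_2+\frac1k\Big)+k(n-1)\frac{\omega^2-1}{2\omega\omega'},
\end{aligned}\right.
\qquad\Psi:=\frac{v^2-\omega^2}{2\omega\omega'} .
\end{equation}
The forcing in \eqref{relaxed} adds $2k\mu h/(jK_0)$ to $dX_2/d\eta$.

The expansions at the special points show that, on each $U_l$,
\[
|q'/q|+|b'/b|+|K_0'/K_0|+|\omega\omega'|^{-1}\le C/\rho .
\]
They also show that $\rho|\omega'|$ is at most $C$ times the distance from $\omega$ to the zeros and poles of $\Phi$. Thus $\Phi(\omega+\rho\omega's)/\Phi(\omega)$ is holomorphic and uniformly bounded for $|s|\le c$. Consequently $\Psi$ is holomorphic for $|X_1|\le c\rho$, and $\Psi=X_1+O(|X_1|^2/\rho)$. In terms of $X_\pm=X_1\pm X_2$, the system \eqref{sys} reads
\begin{equation}\label{diag}
X_\pm'=\pm kX_\pm+\mathcal N_\pm(\chi,X),\qquad\mathcal N_\pm=\frac{e'}eX_\pm-\frac{q'}{2q}X_\mp+\mathcal R_\pm(\chi,X),
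\end{equation}
where, for $|X|\le c\rho$,
\begin{equation}\label{R}
|\mathcal R(\chi,0)|\le\frac C{k\rho},\qquad|D_X\mathcal R|\le C\Big(\frac1k+\frac{k|X|}\rho\Big).
\end{equation}

Let $U_l^k\subset U_l$ be the convex set obtained by replacing each special vertex $\chi_*$ by $(1-M/k)\chi_*$. On this set, $\rho\ge cM/k$.

\begin{lem}\label{l:kite}
Let $M$ be fixed and large enough. For large $k$, and for any data $X_-(0)$ and $X_+(\xi_l)$ of size $O(k^{-2})$, the system \eqref{diag} has a solution on $U_l^k$ with these data, holomorphic inside, such that $|X|\le1/k$ and
\begin{equation}\label{Xbound}
|X(\chi)|\le\frac C{k^2\rho(\chi)}\qquad\text{if }|\arg\chi|\le\varphi_0 .
\end{equation}
If $l=0$ or $l=Q$, it coincides on the arc of $\mathcal C$ from $0$ to $\xi_l$ with any solution along this arc that has the same data and satisfies $|X|\le1/k$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:kite}]
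We solve
\begin{align*}
X_+(\chi)&=e^{k(\chi-\xi_l)}X_+(\xi_l)+\int_{\xi_l}^\chi e^{k(\chi-s)}\mathcal N_+(s,X(s))\,ds,\\
X_-(\chi)&=e^{-k\chi}X_-(0)+\int_0^\chi e^{-k(\chi-s)}\mathcal N_-(s,X(s))\,ds
\end{align*}
among continuous functions, holomorphic inside, with $|X|\le1/k$. For such functions, $|\mathcal N|\le C/(k\rho)$ and $|D_X\mathcal N|\le C/\rho$. We integrate along segments, on which $\rho(\chi)/\rho(s)\le1+k|\chi-s|$. If the segment makes an angle at least $c$ with the vertical, then
\[
\int e^{-k|\Re(\chi-s)|}\frac{|ds|}{\rho(s)}\le\frac C{k\rho(\chi)}\le\frac CM .
\]
This covers all cases except the second integral when $l\in\{0,Q\}$, $\chi$ is near $0$ and $|\arg\chi|>\varphi_0$. There $\rho\asymp1$ and $\Re\chi\ge c|\chi|^2$, so the integral is $O(k^{-1/2})$. The equations thus define a contraction, and \eqref{Xbound} follows. Along the arc of $\mathcal C$, the same integrals are $O(k^{-1/2})$, which gives the last assertion.
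\end{proof}

We now relate these solutions to $\mu$.

\begin{lem}\label{l:tip}
Let $(n,\mu)$ be admissible and $k$ large. There exist solutions $X^l$ of \eqref{diag} on $U_l^k$, $0\le l\le Q$, that satisfy \eqref{Xbound} and, as $k\to\infty$,
\[
X_+^Q(0)-X_+^0(0)=-\frac{ih_1}{d(0)}\,\mu\,(1+o(1)),\qquad X_-^Q(0)-X_-^0(0)=O(|\mu|),
\]
as well as $X_-^l(0)=X_-^0(0)$ for $l<Q$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:tip}]
Let $X$ be the function on $\mathcal C$ defined by $n$. On the arc from $\xi_0$ to $\xi_Q$ we have $X_1=O(\sigma)$, since $v-\omega=O(\sigma)$. Consider a subarc of length $1/k$. By the second equation of \eqref{sys}, including the forcing, the oscillation of $X_2$ on it is at most $C\sigma+Ck^{-1}\sup|X_2|$. By the first equation, $k\int nX_2\,d\chi=O(\sigma)$. Hence $X_2=O(\sigma)$.

Let $X^Q$ be the solution of the unforced system \eqref{diag} along $\{\eta\ge0\}$ that equals $X$ for $\eta\ge1/k$. Let $X^0$ be the solution along $\{\eta\le0\}$ that equals $X$ for $\eta\le-1/k$. Both are $O(\sigma)$ by Gronwall's lemma, and Lemma~\ref{l:kite} extends them to $U_Q^k$ and $U_0^k$.

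We use the variable $s=k\eta$, and recall that $\chi_\eta(0)=ik_0$ and $K_0(0)=2d(0)$. The difference $Z=X-X^Q$ satisfies $Z(1)=0$ and
\[
\frac{dZ_\pm}{ds}=\pm ik_0Z_\pm\pm\frac{\mu h_0(s)}{d(0)}+o(1)(|Z|+|\mu|),\qquad0\le s\le1 .
\]
The difference $X-X^0$ satisfies the same equation on $[-1,0]$, and vanishes at $-1$. Therefore
\[
X_\pm^Q(0)-X_\pm^0(0)=\pm\frac\mu{d(0)}\int_{-1}^1e^{\mp ik_0s}h_0(s)\,ds+o(1)|\mu| .
\]
For $0<l<Q$, we define $X^l$ by Lemma~\ref{l:kite}, with $X^l_-(0)=X_-^0(0)$ and $X_+^l(\xi_l)=0$.
\end{proof}

\subsection{The equation near a singular point}

Near a singular point $\chi_*$, we put $t=k(\chi-\chi_*)$ and $x=kX$. As $k\to\infty$, the relation defining $X_1$ becomes $(v/\omega)^{-N-1}=1-(N+1)\gamma x_1/t$. The system \eqref{sys} then converges, locally uniformly, to
\begin{equation}\label{inner}
\left\{\begin{aligned}
\dot x_1&=x_2+(3-6\gamma)\frac{x_1}t,\\
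\dot x_2&=t\,\psi\Big(\frac{x_1}t\Big)+(2-4\gamma)\frac{x_2+1}t,
\end{aligned}\right.
\qquad\psi(s)=\frac{\big(1-(N+1)\gamma s\big)^{-\frac2{N+1}}-1}{2\gamma},
\end{equation}
where dots denote $d/dt$. This limit is the same at all singular points. It has the form \eqref{diag}, \eqref{R}, with $k=1$, $\rho=|t|$, $e=(-t)^{1+\beta}$, and without the term $1/k$ in the bound on $D_X\mathcal R$. We fix $\Lambda_0>\tan\varphi_0$ and set
\[
\mathcal S=\{t:\ \Im t+\Lambda_0|\Re t|>M_0\}.
\]

\begin{lem}\label{l:inner}
If $M_0$ is large, \eqref{inner} has a holomorphic solution $x^\uparrow=O(1/|t|)$ on $\mathcal S$. Any solution that is $O(1/|t|)$ in the far part of a sector around the positive imaginary axis coincides there with $x^\uparrow$. Let $x^\downarrow(t)=\overline{x^\uparrow(\bar t)}$. There exists $S\in i\mathbb R$, $S\ne0$, such that
\begin{equation}\label{stokes}
x_+^\uparrow(t)-x_+^\downarrow(t)=(-t)^{1+\beta}e^t\big(S+O(1/|t|)\big)\qquad\text{as }t\to\infty,\ |\arg(-t)|\le\varphi_0 .
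\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:inner}]
\emph{Step 1: existence and uniqueness.} The rays issued from a point of $\mathcal S$ in the directions $\pm1+i\Lambda_0$ stay in $\mathcal S$. We use the integral equations of Lemma~\ref{l:kite}, integrating $x_\pm$ from infinity along these rays. They define a contraction on $\{|x|\le1\}$, and the fixed point is $O(1/|t|)$. Two solutions that are $O(1/|t|)$ in a thin sector satisfy the same equations along steeper rays. They therefore agree in a translate of the sector, and then on its far part by analytic continuation.

\emph{Step 2: the difference.} Write $x^\uparrow-x^\downarrow=(-t)^{1+\beta}e^tW$. On each ray $t=-\tau e^{i\varphi}$, $|\varphi|\le\varphi_0$, the function $W$ satisfies the hypotheses of Lemma~\ref{l:transfer}(ii). Thus $W_+=O(1)$ and $W_-=O(1/|t|)$, uniformly in the sector. The equation then gives $\dot W_+=O(|t|^{-2})$, which proves \eqref{stokes} for some $S$. Taking $t$ real shows that $S\in i\mathbb R$. By the same lemma, $S=0$ implies $W\equiv0$.

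\emph{Step 3: $S\ne0$.} The system is invariant under $(x_1,x_2)(t)\mapsto(-x_1,x_2)(-t)$. By uniqueness, this transformation exchanges $x^\uparrow$ and $x^\downarrow$. The intersection of their domains has two components, which are exchanged by $t\mapsto-t$. If $S=0$, the two solutions agree on the left component, and hence on both. They then define a single solution $x=O(1/t)$, holomorphic in a neighbourhood of infinity.

Let $Y=-x_1/t=\sum_{l\ge2}Y_lt^{-l}$, which is a convergent series, and let $Z=-\psi(-Y)$. From \eqref{inner}, $x_2=-t\dot Y+(2-6\gamma)Y$ and
\[
Z=\frac{2-4\gamma}{t^2}+\sum_{l\ge2}(l+2-4\gamma)(l+2-6\gamma)\frac{Y_l}{t^{l+2}},\qquad
Y=\frac{(1-2\gamma Z)^{-\frac{N+1}2}-1}{(N+1)\gamma}.
\]
The last expression is $Z$ plus higher powers of $Z$ with positive coefficients. Moreover $2-6\gamma=(N+1)\gamma>0$. Hence $Y_2>0$ and, by induction, $Y_l\ge0$ and $Y_{l+2}\ge l^2Y_l$ for all $l$. The series diverges, which is a contradiction.
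\end{proof}

\subsection{Asymptotic behaviour of the defect}

\begin{prop}\label{p:mu}
Let $d,\lambda$ satisfy Assumption~\ref{ass}. There exists $c_*\in\mathbb R\setminus\{0\}$ such that, for each $\Lambda$ and uniformly over admissible solutions,
\[
\mu=k^\beta e^{-kA}\big(c_*\Theta(k)+o(1)\big)\qquad\text{as }k\to\infty .
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{p:mu}]
We consider any sequence of admissible solutions with $k\to\infty$. Let $\Delta^l=X^l-X^{l-1}$, for $1\le l\le Q$, and let $L$ be a large fixed number. On the common edge of $U^k_{l-1}$ and $U^k_l$, we write
\[
\chi=\chi_l-\frac{\tau e^{i\varphi}}k,\qquad\varphi=\arg\chi_l,\qquad L\le\tau\le T:=k|\chi_l|,\qquad\Delta^l=e(\chi)\,e^{k(\chi-\chi_l)}W^l .
\]
There $\rho\asymp\tau/k$, and $|D_X\mathcal R|\le C/(k\rho^2)$ by \eqref{R} and \eqref{Xbound}. Subtracting the equations \eqref{diag} for $X^l$ and $X^{l-1}$, we see that $W^l$ satisfies the hypotheses of Lemma~\ref{l:transfer}(i). Since $\tau=T$ corresponds to $\chi=0$, we get
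\begin{equation}\label{prop}
\big|\Delta_+^l(0)-e(0)e^{-k\chi_l}W_+^l(L)\big|\le\frac CL\Big(e^{-kA}|W_+^l(L)|+|\Delta_-^l(0)|\Big).
\end{equation}

If $\chi_l$ is critical, then at $\tau=L$ we have $\Delta^l=O(1/k)$ and $|e|\asymp(k/L)^{5/2}$. Hence $W_+^l(L)=O(k^{-7/2})=o(k^\beta)$.

Suppose now that $\chi_l=A+iB$ is singular. The functions $kX^l(\chi_l+t/k)$ are defined on convex sets that exhaust a closed sector. This sector contains the upward direction in its interior, and one of its edges lies on the ray $t=-\tau e^{i\varphi}$. By \eqref{Xbound} and \eqref{diag}, on compact subsets these functions are bounded by $C/|t|$ and have bounded derivatives. Every limit solves \eqref{inner}, and so equals $x^\uparrow$ for large $|t|$ by Lemma~\ref{l:inner}. In the same way, $kX^{l-1}(\chi_l+t/k)$ converges to $x^\downarrow$. We evaluate these limits at $t=-Le^{i\varphi}$ and use \eqref{eB} and \eqref{stokes}:
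\[
\lim_{k\to\infty}k^{-\beta}W_+^l(L)=e_B^{-1}\big(S+O(1/L)\big).
\]

We sum \eqref{prop} over $l$. By Lemma~\ref{l:tip}, $\Delta_-^l(0)=0$ for $l<Q$, and $\Delta_-^Q(0)=O(|\mu|)$. By the symmetry of $\mathcal B$ and of the phases, $\sum_Be_B^{-1}e^{-ikB}=\Theta(k)/|e_B|$. Using Lemma~\ref{l:tip} again for the sum of the $\Delta^l_+(0)$, we obtain
\[
\Big|\frac{ih_1}{d(0)}\,\mu+\frac{e(0)S}{|e_B|}\,k^\beta e^{-kA}\,\Theta(k)\Big|\le\Big(\frac CL+o(1)\Big)\big(|\mu|+k^\beta e^{-kA}\big).
\]
This shows first that $\mu=O(k^\beta e^{-kA})$. Letting $k\to\infty$ and then $L\to\infty$ gives the result, with $c_*=i\,d(0)e(0)S/(h_1|e_B|)$. This number is real and nonzero by Lemma~\ref{l:inner}.
\end{proof}

\subsection{Construction of a finger}\label{ss:end}

\begin{lem}\label{l:sign}
If $d(it)=0$ for some real $t$, then $\mathcal B\ne\{0\}$. If $\mathcal B\ne\{0\}$, there exist $\delta,l_*>0$ such that every interval of length $l_*$ contains a point where $\Theta\ge\delta$ and a point where $\Theta\le-\delta$.
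\end{lem}

\begin{proof}[Proof of Lemma \ref{l:sign}]
If $\mathcal B=\{0\}$, then $\omega$ is real on $[0,A)$ and decreases from $1$ to $0$, with $\omega'\ne0$. By \eqref{omega}, $D>0$ on $(0,1]$. Since $d(\pm it)=D(e^{-t})$, this proves the first claim.

Suppose that $\mathcal B$ contains some $B>0$, and that $\pm\Theta\ge0$ on $\mathbb R$. The mean value $\bar\Theta$ of $\Theta$ is $0$, $1$ or $-1$. The nonnegative almost periodic function
\[
\pm\Theta(k)\big(1\mp\cos(kB+\varphi_B)\big)
\]
has mean value $\pm\bar\Theta-1\le0$. It therefore vanishes identically, which is impossible. So $\Theta$ takes both signs, and the second claim follows from almost periodicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
The solutions of Proposition~\ref{p:relaxed} are admissible, with a fixed $\Lambda$. By Proposition~\ref{p:mu} and Lemma~\ref{l:sign}, the continuous function $\mu(k)$ changes sign in every interval of length $l_*$ that lies far enough to the right. At each of its zeros, Lemma~\ref{l:finger} provides a regular finger.
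\end{proof}

\section{Proof of Theorem \ref{th2}}\label{s:2}

A $\Lambda$-regular finger defines an admissible solution of \eqref{relaxed} with $\mu=0$. Proposition~\ref{p:mu} then gives (a).

In the situation of (b), Proposition~\ref{p:mu} shows that the defects $\mu(k)$ and $\mu(k')$ of Proposition~\ref{p:relaxed} have opposite signs. We conclude by continuity and Lemma~\ref{l:finger}.

If $\mathcal B\ne\{0\}$, (c) follows from (b) and Lemma~\ref{l:sign}. If $\mathcal B=\{0\}$, then $e_0$ is real, so that $|\Theta|\equiv1$, and (c) follows from (a). \qed

\section{Proof of Theorem \ref{th3}}\label{s:3}

By Theorem~\ref{th2}(a) and (b), it is enough to prove the following result, since the zeros of this $\Theta$ are simple and are given by $kB\in\pi(\mathbb Z+\frac1{22})$.

\begin{prop}\label{p:four}
Under the hypotheses of Theorem~\ref{th3}, $\mathcal B=\{-B,B\}$ and $\Theta(k)=2\cos(kB+5\pi/11)$.
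\end{prop}

\begin{proof}[Proof of Proposition \ref{p:four}]
\emph{Step 1: $\Re\omega>0$ in $\mathcal O_A$.} This holds on $\mathcal C$. If it fails in $\mathcal O_A$, consider the leftmost vertical chord on which $\Re\omega$ vanishes. At an interior point of this chord $\Re\omega$ has a minimum equal to $0$, so that $\omega'$ is real there. Then $V(\omega)=\omega'^2>0$. But $D$ and $J$ are even, so $V$ is purely imaginary on the imaginary axis. This is a contradiction.

\emph{Step 2: the singular points.} Here $D=1-\alpha(\omega^4+\omega^{-4})/2$, and the zeros of $J$ are imaginary. The only zero of $V$ in the right half-disc is therefore $\omega_0=e^{-t_0}$, and it is simple. On this half-disc, slit along $(0,\omega_0]$, the function
\[
\hat\chi(\omega)=-\int_1^\omega V^{-1/2}
\]
is single-valued. On both sides of the slit its real part is $A_0:=\int_{\omega_0}^1V^{-1/2}$. Its two limits at $0$ are $A_0\pm i\int_0^{\omega_0}|V|^{-1/2}=A_0\pm iB$, as the substitution $\omega=e^{-t}$ shows.

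We have $A\le A_0$, since otherwise $\omega'$ would vanish at the point $A_0\in\mathcal O_A$. The identity $\hat\chi(\omega(\chi))=\chi$ holds near $0$. It extends to the connected set $\mathcal O_A$: by Step 1, $\omega$ stays in the half-disc, and it cannot reach the slit while $\Re\chi<A_0$. Letting $\omega\to0$, we find that $A=A_0$ and $\mathcal B=\{-B,B\}$.

\emph{Step 3: the phase.} On $[0,A)$ we have $q>0$, and $q$ has a simple zero at $A$. On the open segment from $A$ to $A+iB$, $\omega$ is real and decreases from $\omega_0$ to $0$, so that $q^2<0$ and $J>0$. Turning around $A$ inside $\mathcal O_A$, we find $\arg q=-\pi/2$ on this segment, and hence $\arg e=5\pi/4$. There $\arg(A+iB-\chi)=\pi/2$. Since $1+\beta=35/22$ for $N=4$, \eqref{eB} gives
\[
\varphi_B=\frac{5\pi}4-\frac{35\pi}{44}=\frac{5\pi}{11}.\qedhere
\]
\end{proof}

\begin{Rk}
For $d\equiv1$, Steps 1 and 2 apply without a slit and give $\mathcal B=\{0\}$. Theorem~\ref{th2}(c) then agrees with the nonexistence results of \cite{TX,Xie}.
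\end{Rk}

\appendix
\section{Appendix}

\subsection{Linear estimates on the real line}\label{a:lin}

Let $P$ be the orthogonal projection of $L^2$ on $\mathcal H^2$:
\[
Pw(y)=\frac1{2\pi}\int\frac{w(s)}{y-is}\,ds .
\]
It keeps the Fourier modes $e^{-i\xi\eta}$ with $\xi>0$, and it preserves the symmetry $w(-\eta)=\overline{w(\eta)}$. For real $f$ we have $2\Re Pf=f$. We set $\Pi=P$ if $\lambda=0$, and
\[
\Pi w=Pw-\frac{p_0(1/\eps)\,(Pw)(1/\eps)}{p_0}\qquad\text{if }\lambda>0 .
\]
In the second case $\Pi w$ vanishes at $1/\eps$. If $w$ is symmetric, then $Pw-\Pi w$ is a real multiple of $1/p_0$, with a coefficient $O(\|w\|)$.

For $f\in\mathcal Y$, let $Ef=2iP(p_0^mf)$, which is symmetric. For test functions, $p_0Pw-P(p_0w)=\frac1{2\pi}\int w$. If $f$ is real and odd, this constant is zero for $w=f$, and purely imaginary for $w=f/p_0$. By density,
\begin{equation}\label{Eid}
\Im(p_0^{-m}Ef)=\Im\big(p_0^{-m}\Pi(2ip_0^mf)\big)=f\qquad\text{for all }f\in\mathcal Y .
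\end{equation}

\begin{lem}\label{l:comm}
For $w\in\mathcal X$, $\|\mathcal LPw-P\mathcal Lw\|\le C\sigma\|w\|$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:comm}]
Test functions are dense in $\mathcal X$. For such a function we integrate twice by parts. This shows that $a\,\partial_\eta^2Pw-P(a\,\partial_\eta^2w)$ is given by a constant multiple of the kernel
\[
\frac{a(\eta)-a(s)-a_\eta(s)(\eta-s)-\frac12a_{\eta\eta}(s)(\eta-s)^2}{(\eta-s)^3}.
\]
We use $|a_{\eta\eta\eta}|\le C/\jp\eta$ when $|\eta-s|\le\jp s/2$, and $|a_{\eta\eta}|\le C$ otherwise. The kernel is then $O(1/(|\eta|+|s|))$, and Hilbert's inequality concludes the proof.
\end{proof}

\begin{lem}\label{l:inverse}
For large $k$ there exist linear maps $\mathcal T:\mathcal Y\to\mathcal X\cap\mathcal H^2$ and $\mu:\mathcal Y\to\mathbb R$, continuous in $k$, such that $(\mathcal Tf)(1/\eps)=0$ if $\lambda>0$, and
\[
\|\mathcal Tf\|_k+|\mu(f)|\le Ck^{3/4}\|f\|_{\mathcal Y},\qquad\big\|\Im(p_0^{-m}\mathcal L\mathcal Tf)-f-\mu(f)h\big\|_{\mathcal Y}\le Ck^{-1/4}\|f\|_{\mathcal Y}.
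\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:inverse}]
Let $\zeta(\eta)=\overline{\chi(\eta)}$, so that $a=-\zeta_\eta^{-2}$ and $|\zeta_\eta|\asymp r$. Let $x=\Re\zeta$. By \eqref{chi}, $x$ is even and $x_\eta\asymp r\eta/\jp\eta$ for $\eta>0$. It follows that
\begin{equation}\label{xr}
|(\log r)_\eta|\le C|x_\eta|,\qquad r\,|d\eta|\le C(1+x^{-1/2})\,|dx| .
\end{equation}

\emph{Step 1: the solvability condition.} Put $\ell(F)=\int e^{-k\zeta}F\zeta_\eta\,d\eta$. This number is purely imaginary if $F$ is symmetric, and $|\ell(F)|\le Ck^{-1/4}\|F\|$ by \eqref{xr}. Since $h_0$ is odd, $Ph_0\in L^1$. By dominated convergence,
\[
k\,\ell(Ph)\longrightarrow-ik_0\int e^{ik_0s}Ph_0(s)\,ds=k_0h_1 .
\]
As $\|(p_0^m-1)h\|\le Ck^{-3/2}$, we get $|\ell(Eh)|\ge c/k$. We define
\[
\mu(f)=-\ell(Ef)/\ell(Eh)\in\mathbb R,\qquad F=E(f+\mu(f)h).
\]
Then $\ell(F)=0$ and $|\mu(f)|\le Ck^{3/4}\|f\|_{\mathcal Y}$. Since $\|h\|_{\mathcal Y}\le Ck^{-1/2}$, we also have $\|F\|\le Ck^{1/4}\|f\|_{\mathcal Y}$.

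\emph{Step 2: an explicit inverse.} Let
\[
I_1(\eta)=\int_0^\eta e^{-k(\zeta(\eta)-\zeta(s))}F\,d\zeta(s),\qquad I_2(\eta)=\int_\eta^{\pm\infty}e^{k(\zeta(\eta)-\zeta(s))}F\,d\zeta(s).
\]
The two signs give the same function because $\ell(F)=0$, and we use the sign of $\eta$. The function $w=\frac k2(I_1+I_2)$ is symmetric, and
\[
w_\zeta=\tfrac12k^2(I_2-I_1),\qquad w-\sigma w_{\zeta\zeta}=F .
\]
The kernels of $kI_1$ and $kI_2$ vanish for $\eta s<0$, and are bounded by $Ck\,e^{-k|x(\eta)-x(s)|}r(s)$. By \eqref{xr}, their integrals in either variable are $O(k^{1/2})$. Schur's test gives
\[
\|w\|_k\le Ck^{1/2}\|F\|\le Ck^{3/4}\|f\|_{\mathcal Y}.
\]
Moreover $\mathcal Lw-F=-\sigma\zeta_{\eta\eta}\zeta_\eta^{-2}w_\zeta$, and $|\zeta_{\eta\eta}|\le Cr^2$. Hence $\|\mathcal Lw-F\|\le Ck^{-1}\|w\|_k$.

\emph{Step 3: projection.} Since $PF=F$, Lemma~\ref{l:comm} gives $\|\mathcal LPw-F\|\le Ck^{-1/4}\|f\|_{\mathcal Y}$. By \eqref{sob}, $\|Pw\|_k\le Ck^{3/4}\|f\|_{\mathcal Y}$. We set $\mathcal Tf=\Pi w$. When $\lambda>0$, we have $\|1/p_0\|_k\le C$ and $\|\Im(p_0\mathcal L(1/p_0))\|_{\mathcal Y}\le C\sigma$, so that replacing $P$ by $\Pi$ does not affect the estimates. We conclude with \eqref{Eid}. The derivatives of the kernels with respect to $k$ also satisfy Schur's test, locally uniformly in $k$, which gives the continuity.
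\end{proof}

\subsection{A property of linear differential systems}

\begin{lem}\label{l:transfer}
Let $\varphi_0<\pi/2$ and $C_0>0$. There exist $L_0$ and $C$ with the following property. Let $|\varphi|\le\varphi_0$ and $L_0\le L<T\le\infty$, and let $W$ solve
\[
\frac{dW_+}{d\tau}=a_{11}W_++a_{12}W_-,\qquad\frac{dW_-}{d\tau}=2e^{i\varphi}W_-+a_{21}W_++a_{22}W_-
\]
between $L$ and $T$. Assume that the coefficients are continuous, that $|a_{11}|\le C_0/\tau^2$, and that the three others are bounded by $C_0/\tau$.
\begin{description}
\item[(i)] If $T<\infty$, then $|W_+(T)-W_+(L)|\le C\big(|W_+(L)|+|W_-(T)|\big)/L$.
\item[(ii)] If $T=\infty$ and $W=O(e^{\tau\cos\varphi})$, then $|W_+(\tau)-W_+(L)|\le C|W_+(L)|/L$ and $|W_-(\tau)|\le C|W_+(L)|/\tau$ for all $\tau\ge L$.
\end{description}
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:transfer}]
Let $T<\infty$ and $\mathcal M=\sup|W|$. We integrate the second equation backwards from $T$, and then the first one forwards from $L$:
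\[
|W_-(\tau)|\le e^{-c(T-\tau)}|W_-(T)|+\frac{C\mathcal M}\tau,\qquad|W_+(\tau)-W_+(L)|\le\frac CL\big(\mathcal M+|W_-(T)|\big).
\]
For large $L$ this gives $\mathcal M\le C(|W_+(L)|+|W_-(T)|)$, and (i) follows.

For $T=\infty$, the same integral equations, without the term $W_-(T)$, define a contraction on bounded functions. They have a bounded solution $W^*$ with $W_+^*(L)=1$, which satisfies the estimates of (ii). By Liouville's formula, the Wronskian of $W$ and $W^*$ either vanishes or has modulus at least $c\,\tau^{-C}e^{2\tau\cos\varphi}$. The growth condition excludes the second possibility. Hence $W=W_+(L)W^*$.
\end{proof}

\end{document}
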